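\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\TT}{\mathbb{T}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
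\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\per}{per}

\title{Selmer Stacks and Chabauty--Skolem Finiteness for Relative Completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kantor's Chabauty--Kim theory for relative completions rests on Selmer stacks whose representability and algebraicity were left open, and its Diophantine applications have been conditional. We show that the cohomology and Selmer stacks are representable without passing to strata, and that the weight-restricted global Selmer stack is algebraic of finite type. The Chabauty--Kim diagram needs no simple-connectedness hypothesis.

We then prove unconditionally that the method succeeds at its first unipotent level. For any curve over any number field, any prime $p$, and any smooth proper family with infinite monodromy, the abelianized unipotent radical of the relative completion cuts out a finite subset of each compact set of $p$-adic points. This recovers the theorems of Faltings and Siegel. For modular curves over $\Q$, Eisenstein classes suffice.
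\end{abstract}

\maketitle

\section{Introduction}

Kim's method \cite{Kim} studies rational points through the unipotent fundamental group, while the method of Lawrence and Venkatesh \cite{LV} uses the reductive monodromy of a family. Kantor \cite{Kan} proposed to combine the two by means of relative completions. His programme has a foundational part, which is to show that the resulting Selmer stacks are algebraic, and an arithmetic part, which is to show that they are small enough to force finiteness. In this paper we carry out both.

\subsection{The method of Chabauty, Kim, and Kantor}
Let $F$ be a number field and $\Sigma$ a finite set of finite places. Let $\mathcal X$ be the complement of a relative normal crossings divisor in a smooth proper $\cO_{F,\Sigma}$-scheme, with geometrically connected generic fiber $X$ and a basepoint $b\in\mathcal X(\cO_{F,\Sigma})$. Fix a smooth proper morphism $\pi\colon\mathcal Y\to\mathcal X$ and a prime $p$. Put $\mathcal L=R^q\pi_*\Qp$ and $T=\Sigma\cup\{v\mid p\}$.

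The geometric monodromy group $S$ of $\mathcal L$ has semisimple identity component, by a theorem of Deligne. The relative completion of $\pi_1(\bar X,b)$ is an extension
\[1\to\mathcal U\to\mathcal G\to S\to1\]
with $\mathcal U$ pro-unipotent, and $G_T=G_{F,T}$ acts on it. A \emph{level} is a Galois-stable quotient $N$ of $\mathcal G$ of finite type which lies above $S$. We call it \emph{abelian} if $\ker(N\to S)$ is abelian. Each point $x$ has a path torsor $P_{b,x}$ under $N$.

By Faltings' lemma, there are only finitely many pseudocharacters of $G_T$ of dimension $\operatorname{rk}\mathcal L$ whose Frobenius polynomials outside $T$ have coefficients in $\Z$ and are pure of weight $q$. Call this set $\bt$. We understand Kantor's weight restriction to mean that the trace of the twisted action on $\mathcal L_b$ lies in $\bt$. His \emph{type} $\mathbf r$ consists of a Hodge type, finitely many residual pseudorepresentations, and in the global case the weight restriction.

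Kantor defines Selmer stacks $H^1_{f,\mathbf r}$ and proves that path torsors land in them if $S$ is simply connected \cite[\S1.2]{Kan}. He shows that the ambient stacks $H^1$ become representable after stratification \cite[Theorem 4.0.1]{Kan}. He asks whether the global Selmer stack is algebraic after stratification, assuming a formal GAGA hypothesis called FGAMS.

\subsection{Main results}

\subsubsection*{\'Etale realizations}
Neither the stratification nor FGAMS is needed.

\begin{mainthm}[Theorems \ref{rigid} and \ref{algebraic}]\label{A}
Let $N$ be a level, and let $G$ be $G_T$ or $G_{F_v}$ with $v\mid p$. Then $H^1(G,N)$ is the quotient of a rigid space by $N^{an}$. If the action on $N$ is crystalline, then $H^1_{f,\mathbf r}(G,N)$ is a Zariski closed substack, and $H^1_{f,\mathbf r}(G_T,N)$ is the analytification of $[Z/N]$ for an affine $\Qp$-scheme $Z$ of finite type. The same holds for the de Rham Selmer stacks $H^1_{g,\mathbf r}$.
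\end{mainthm}

\subsubsection*{The Chabauty--Kim diagram}
Path torsors are always de Rham. At integral points they are crystalline under the hypotheses of Olsson's comparison theorem \cite[Theorem 1.11]{Ols}, on which Kantor's construction also relies.

\begin{mainthm}[Section \ref{diagram}]\label{B}
Suppose that $\mathcal L_b$ and the path torsors of integral points are crystalline above $p$. For $v\mid p$ there are an algebraic stack $\mathcal M$ and a commutative diagram
\[
\begin{tikzcd}
\mathcal X(\cO_{F,\Sigma})\arrow{r}\arrow{d}&\mathcal X(\cO_{F_v})\arrow{d}\arrow{dr}\\
H^1_{f,\mathbf r}(G_T,N)\arrow{r}{res}&H^1_{f,\mathbf r}(G_{F_v},N)\arrow{r}{D_{crys}}&\mathcal M^{an}
\end{tikzcd}
\]
whose bottom composite is a morphism of algebraic stacks. Nothing is assumed about $S$ or about the centralizer of Frobenius.
\end{mainthm}

\subsubsection*{Finiteness}
Let $X(F\otimes\Qp)_N$ be the set of $(x_v)_{v\mid p}$ for which the torsors $P_{b,x_v}$ are the restrictions of a single de Rham cocycle $G_T\to N(\Qp)$ with trace in $\bt$. This locus contains $\mathcal X(\cO_{F,\Sigma})$. It shrinks as the level grows, and also when crystalline conditions are added.

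\begin{mainthm}[Section \ref{finite}]\label{C}
Suppose that $X$ is a curve and that $S$ is infinite.
\begin{enumerate}
\item For each $x\in X(F\otimes\Qp)$ there is an abelian level at which these global cocycles do not have Zariski dense image in the period domain of $x$.
\item For each compact subset of $X(F\otimes\Qp)$ there is an abelian level $N$ such that $X(F\otimes\Qp)_N$ meets it in a finite set.
\end{enumerate}
\end{mainthm}

Taking a Kodaira--Parshin family gives the Mordell conjecture over $F$. Taking the Legendre family gives finiteness for the unit equation. The hypothesis on $S$ cannot be omitted: for the trivial family on $\mathbb G_m$ over $\Z[1/2]$ and odd $p$, the locus contains all of $\Zp^\times$.

The proof uses no bound on the dimension of a Selmer group. By reciprocity, a global class in the Tate dual of $\mathcal U^{ab}$ gives a nontrivial equation for the Selmer image as soon as it fails to be de Rham. We obtain global classes as moments of norm-compatible systems on a $p$-adic Lie tower of curves. The key result is local (Theorem \ref{local}): a system all of whose moments are de Rham must vanish.

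\subsection{Related results}
The closest work is that of Corwin and Zehavi \cite{CZ}. They prove algebraicity of the part of the Selmer stack on which the reductive torsor is trivial, and they prove that the period map of a residue disc is analytic and Zariski dense. Assuming the Bloch--Kato conjecture, they deduce finiteness over $\Q$: at an abelian level for modular curves, and at a deep level in genus at least two. They call the abelian case \emph{relative Chabauty--Skolem}. Zehavi \cite{Zeh}, extending the Iwasawa-theoretic approach of Coates and Kim \cite{CK}, proves unconditional finiteness for projective curves over $\Q$ at deep levels of the unipotent completion. Theorem \ref{C} is unconditional, holds over every number field, and stays at the abelian level.

Several of our ideas come from elsewhere. The untwisting of cocycles is Kantor's. Cayley--Hamilton algebras and their quotients are used as in \cite{WE,WWE}. The use of Shimizu's theorem for period maps is due to Betts and Stix \cite{Bet,BS}, and the use of Ax--Schanuel over number fields to Dogra and Hast \cite{Dog,Has}. Theorem \ref{local} is in the spirit of the universal norm theorems of \cite{CG,Ber}. Its density step is a relative of the results of \cite{IZ} on closed subfields, and the link between Higgs fields and ramification is studied in depth in \cite{He}.

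\subsection{Future work}
We do not bound the level in Theorem \ref{C}. That theorem concerns the image of the $\Qp$-valued cocycles rather than the scheme-theoretic image of the stack, and it uses all places above $p$ at once. We do not prove a version at a single place.

\subsection{Notation}
The letter $K$ denotes a finite extension of $\Qp$, with maximal unramified subfield $K_0$, and $C=\mathbb C_p$. Stacks are taken in the \'etale topology. The cohomology of a union of finite-dimensional representations means the direct limit of their cohomologies.

\section{Representability of Cohomology and Selmer Stacks}

\subsection{Cocycles as representations}
Let $G$ be a profinite group satisfying Mazur's condition $\Phi_p$, so that the maximal pro-$p$ quotient of each open subgroup is finitely generated. Let $G$ act continuously on an affine algebraic group $N/\Qp$. By this we mean that $\cO(N)$ is a union of finite-dimensional continuous representations. A level has this property: the functions $\sigma\mapsto(\sigma f)(\gamma)$ are continuous for $\gamma\in\pi_1(\bar X,b)$, so Baire's theorem and compactness put each orbit in a finite-dimensional space.

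Choose a finite-dimensional stable subspace generating $\cO(N)$. For a level, add to it the representation $L=\mathcal L_b$. Let $A$ be the Zariski closure of $G$ in the general linear group of this space, and $\alpha\colon G\to A(\Qp)$ the natural map. Then $A$ acts on $N$. Put $H=N\rtimes A$ and choose a faithful representation $W$ of $H$. The rule
\[c\longmapsto\rho_c=c\cdot\alpha\]
identifies continuous cocycles $G\to N(R)$ with continuous homomorphisms $G\to H(R)$ lifting $\alpha$. Cohomologous cocycles correspond to $N(R)$-conjugate homomorphisms. Here $R$ is either affinoid, or of finite type with the inductive limit topology.

For a level, $H$ acts on $L$, and the basepoint gives a homomorphism $\tau\colon\pi_1(\mathcal X[1/p])\to H(\Qp)$. Its restriction $\rho_x$ to the Galois group of a point $x$ corresponds to $P_{b,x}$.

When $G$ is $G_T$ or $G_K$, the word \emph{admissible} will mean crystalline throughout ($*=f$) or de Rham throughout ($*=g$), at all places above $p$. When discussing Selmer conditions we assume that $\alpha$ is admissible. A cocycle over $R$ is admissible if $W\otimes R'$ is admissible for every finite-dimensional quotient $R'$ of $R$. This does not depend on $W$, and it is equivalent to the same condition on the coordinate ring of the torsor.

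\begin{thm}\label{rigid}
The functor of continuous cocycles on affinoid algebras is represented by a rigid space $Z^1(G,N)$. The admissible cocycles for which $W$ has Hodge--Tate weights in a given bounded interval form a Zariski closed subspace.
\end{thm}

\begin{proof}
By Chenevier \cite{Che}, continuous pseudocharacters of dimension $\dim W$ over affinoid algebras are represented by the disjoint union of the generic fibers of the pseudodeformation rings $R_{\bar D}$. By \cite[Proposition 3.6]{WE}, the Cayley--Hamilton quotient $\cE_{\bar D}$ of $R_{\bar D}[[G]]$ is a finite module over the Noetherian ring $R_{\bar D}$, with its adic topology.

Given $R_{\bar D}\to R$, a continuous representation on $W\otimes R$ with this pseudocharacter is therefore the same as a trace-preserving $R_{\bar D}$-algebra map $\cE_{\bar D}\to\End(W)\otimes R$. Such maps form an affine $R_{\bar D}$-scheme of finite type, which we analytify over the generic fiber. The conditions that each $\rho(\sigma)$ lie in $H$ and map to $\alpha(\sigma)$ are Zariski closed. This proves the first assertion.

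For the second we use \cite{BC,Bel}: a family of representations over an affinoid has a closed subspace whose points with values in finite $\Qp$-algebras are exactly the admissible specializations with weights in the given interval. This property determines the subspaces, so they glue.
\end{proof}

Thus $H^1(G,N)=[Z^1(G,N)/N^{an}]$. For a level, the kernel of $N$ on $L$ is unipotent, and so:
\begin{equation}\label{devissage}
\parbox{0.85\textwidth}{every representation of $H$ is an iterated extension of subquotients of tensor constructions on $L$ and on representations of $A$.}
\end{equation}
In particular a Hodge type for $L$ bounds the weights of $W$. The Hodge type is locally constant on the admissible locus, the residual pseudorepresentation is locally constant everywhere, and the condition on traces is closed. Hence $H^1_{*,\mathbf r}(G,N)$ is a closed substack.

\subsection{Algebraicity}
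Call a collection of continuous $G$-modules of the form $V\otimes R$ \emph{bounded} if all its members are killed by the annihilator in $\Qp[G]$ of one finite-dimensional continuous representation. Subquotients, tensor products and duals preserve boundedness. The next lemma shows that extensions do too.

\begin{lem}\label{bounded}
Let $I$ be the annihilator of a finite-dimensional continuous representation. A collection killed by a fixed power $I^m$ is bounded.
\end{lem}

\begin{proof}
Let $G_0$ be an open normal subgroup acting on the given representation through a pro-$p$ group. The kernel of that action is unipotent on each member, so $G_0$ acts on each member through a pro-$p$ group. By $\Phi_p$, the whole collection factors through one topologically finitely generated quotient of $G$. Let $G'\subseteq G$ be a finitely generated subgroup that is dense in this quotient.

The ideal $I'=I\cap\Qp[G']$ has finite codimension in a finitely generated algebra, so $I'^m$ has finite codimension too. The image of $\Qp[G']$ in each $\End(V)\otimes R$ is thus finite-dimensional, hence closed, and so it contains the image of $G$. All these images are quotients of $\Qp[G']/I'^m$. A finite direct sum of them therefore has the same annihilator as the whole collection, first in $\Qp[G']$ and then by density in $\Qp[G]$.
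\end{proof}

\begin{thm}\label{algebraic}
Let $L$ be a representation of $H$ on which $N$ acts with unipotent kernel, and let $\bt$ be a finite set of continuous $\Qp$-valued pseudocharacters. The cocycles whose trace on $L$ lies locally in $\bt$ form an affine $\Qp$-scheme of finite type. The admissible ones form a closed subscheme $Z^1_{*,\bt}(G,N)$. The analytifications of these schemes are the corresponding subspaces of $Z^1(G,N)$.
\end{thm}

\begin{proof}
We may assume $\bt=\{t\}$. Put $d=\dim L$. Some multiple of $t$ is the trace of a semisimple representation over $\Qp$; let $I$ be its annihilator. If $\rho_c$ has trace $t$ on $L\otimes R$ and $u\in I$, then all positive powers of $u$ have trace zero. So $u^d$ acts as zero, by Newton's identities and Cayley--Hamilton. By the Nagata--Higman theorem, $I^{2^d-1}$ acts as zero.

Lemma \ref{bounded} and \eqref{devissage} now show that the modules $W\otimes R$ form a bounded collection. They are thus modules over a single finite-dimensional continuous quotient $\cE$ of $\Qp[G]$. For both kinds of test algebra, our functor is represented by one closed subscheme of the scheme of algebra maps $\cE\to\End(W)$.

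Admissibility is stable under finite sums and subquotients. Hence the left module $\cE$ has a largest admissible quotient $\cE/J$. Right multiplications preserve $J$, so $J$ is a two-sided ideal, and a finite $\cE$-module is admissible exactly when $J$ kills it. By Krull's intersection theorem, the admissible locus is defined by the equations $\rho_c(J)=0$.
\end{proof}

This proves Theorem \ref{A}.

\begin{rem}
Some restriction on traces is necessary. The trace of a fixed element of $G$ is a bounded analytic function, so it is constant on the points of each connected component of an algebraic variety. A substack on which infinitely many pseudocharacters occur is therefore never algebraic of finite type.
\end{rem}

\section{de Rham and Crystalline Realizations; $p$-adic Period Mappings}

\subsection{The period stack and the Chabauty--Kim diagram}\label{diagram}
For a crystalline cocycle $c$ of $G_K$ over $R$, put $\omega_c(V)=D_{crys}(V\otimes R)$ for $V\in\Rep H$. This is an exact tensor functor into filtered $\varphi$-modules that are projective over $K_0\otimes R$ with projective graded pieces, and it commutes with base change.

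For affinoid $R$ these properties are proved in \cite{Bel}. On the scheme $Z^1_{f,\bt}$ they are formal. Indeed, each $V\otimes R$ is a module over a finite-dimensional crystalline quotient $\cE$ of $\Qp[G]$. On $\cE$-modules we have $D_{crys}=D_{crys}(\cE)\otimes_{\cE}-$, and likewise for each $\gr^iD_{dR}$. These functors are exact and commute with direct sums, hence with $\otimes_RM$ for every $R$-module $M$. This gives base change and flatness. Compatibility with $\otimes_R$ follows from compatibility with $\otimes_{\Qp}$ by taking cokernels. The same argument applies to $D_{pst}$ on $Z^1_{g,\bt}$, using a finite extension over which $\cE$ is semistable.

Let $\mathcal M(R)$ be the groupoid of all such tensor functors, equipped with an identification with $\omega_1\otimes R$ on $\Rep A$. Write $N^{crys}$ and $N^{dR}$ for the forms of $N$ given by $\omega_1$, and put $N^0=\Res_{K_0/\Qp}N^{crys}$.

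\'Etale locally, the underlying functor of an object of $\mathcal M$ is $\omega_1\otimes R$. Two Frobenius structures on it differ by a point of $N^0$. Filtrations on a fiber functor are locally split by cocharacters \cite{Zie}. So those that extend the given filtration on $\Rep A$ form a scheme $\cF$ which is a disjoint union of open $N^{dR}$-orbits. Therefore
\[\mathcal M=[(N^0\times\Res_{K/\Qp}\cF)/N^0],\]
where $N^0$ acts on itself by $\varphi$-conjugation. This is an algebraic stack, and $c\mapsto\omega_c$ is a morphism to it from $[Z^1_{f,\bt}/N]$. Sending a point $x$ to $D_{crys}(P_{b,x})$ completes the diagram and proves Theorem \ref{B}.

\begin{rem}
Kantor asks that a torsor $P$ acquire an invariant $B_{crys}$-point locally for the Tate topology. Such points are the points of the smooth scheme $D_{crys}(P)$, so our $H^1_f$ is the \'etale stackification of his. This is why simple-connectedness disappears, as he anticipated. His double quotient is the part of $\mathcal M$ lying over the $\varphi$-conjugacy class of $1$ and one orbit in $\cF$. Other Frobenius classes are needed as soon as one leaves the residue disc of $b$, as observed in \cite{CZ}.
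\end{rem}

\subsection{Density of period mappings}
We need a version of the density theorem of \cite{CZ} that applies in any dimension and without good reduction. We derive it by the monodromy argument of \cite{LV}.

For the moment let $X$ be any smooth geometrically connected variety over $K$, with a basepoint, a smooth proper family and a level $N$. An \emph{unfiltered isomorphism} will mean an isomorphism between functors $D_{pst}$ on $\Rep H$ which is the identity on $\Rep A$ and respects tensor products, Frobenius, monodromy and the Galois action.

\begin{prop}\label{period}
For each $x\in X(K)$ the representation $\rho_x$ is de Rham. Let $N_x$ be the resulting de Rham form of $N$, and $\cF_x$ the $N_x$-orbit of the Hodge filtration.
\begin{enumerate}
\item There is a closed polydisc $B\ni x$, independent of $N$, on which parallel transport gives unfiltered isomorphisms $D_{pst}(\rho_y)\cong D_{pst}(\rho_x)$. The transported filtrations define an analytic map $\Phi\colon B\to\cF_x$.
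\item The differential Galois group is $N_x$. The variety $\cF_x$ is geometrically connected, and $\Phi$ has Zariski dense image.
\end{enumerate}
\end{prop}

\begin{proof}
Finite-dimensional Galois subrepresentations of the coordinate ring of the pro-algebraic fundamental group are de Rham \cite{Pet}, so $\alpha$ is de Rham. Each $V\in\Rep H$ thus gives a local system which is de Rham at the basepoint, hence everywhere \cite{LZ}. By \cite{DLLZ} it has an algebraic filtered connection $D_{dR}(V)$. This construction is compatible with tensor products, pullbacks and cohomology, and $D_{dR}(L)$ is the Gauss--Manin connection.

Take an open polydisc on which $D_{dR}(L)$ is trivial. By \eqref{devissage}, every $D_{dR}(V)$ is trivial there. Let $B$ be a smaller closed polydisc. Shimizu's theorem says that for a de Rham local system with trivial connection on a closed polydisc, parallel transport is induced by an isomorphism on $D_{pst}$; see \cite{Shi}, and \cite{Bet,BS} for this form. Since $B$ is connected and orbits of filtrations are open, $\Phi$ lands in the $N_x^\circ$-orbit. This proves (1).

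Let $M\subseteq N_x$ be the differential Galois group. By the Riemann--Hilbert correspondence for the Gauss--Manin connection, $M$ surjects onto the reductive quotient of $N_x$. Hence $N_x/M$ is a homogeneous space under a unipotent group, and is affine. The comparison theorem for $H^0$ shows that $M$ and $N_x$ have the same invariants in every $D_{dR}(V)_x$. Taking $V\subseteq\cO(N)$, we see that $N_x/M$ has only constant functions. So $M=N_x$.

Finally embed $K$ in $\mathbb C$. The complex period map has the same Taylor series as $\Phi$, hence the same Zariski closure. By analytic continuation this closure is stable under monodromy, and so under $M$. It is irreducible, and (2) follows.
\end{proof}

\subsection{Generic filtrations}
Put $\fs=\operatorname{Lie}S$. A de Rham cocycle in $S(\Qp)$, with associated representation $\rho$, gives a Hodge--Tate grading $\fs\otimes C=\bigoplus\fs^i_\rho$. Here $\fs^i_\rho=\gr^iD_{dR}(\fs)\otimes C(-i)$. We shall impose two conditions on $\rho$.
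\begin{itemize}
\item[(H)] This grading is $S(C)$-conjugate to the grading of $\rho_x$ at a point $x$ of $X$.
\item[(G)] The subspace $\fs_\rho^{\ge1}$ contains no nonzero vector of $\fs$.
\end{itemize}
In (H) we may conjugate by $S^\circ(C)$, because $\cF_x$ is connected. The choice of $x$ is immaterial, because Hodge numbers are locally constant.

\begin{lem}\label{generic}
At the level $N=S$, there is a dense open subset of $\cF_x$ with the following property. If an unfiltered isomorphism $D_{pst}(\rho)\cong D_{pst}(\rho_x)$ carries the filtration of $\rho$ into this subset, then $\rho$ satisfies \textup{(H)} and \textup{(G)}.
\end{lem}

\begin{proof}
Condition (H) holds on all of $\cF_x$, by the Hodge--Tate comparison. The space $\mathfrak h=\fs\cap\fs_\rho^{\ge1}$ is a subrepresentation, and $D_{dR}(\mathfrak h)\subseteq F^1$. By weak admissibility its Frobenius slopes are at least $1$. So $D_{dR}(\mathfrak h)\subseteq F^1\cap\mathfrak n$, where $\mathfrak n\subseteq D_{dR}(\fs)\otimes_K\bar K$ is the part of positive slope. Both $F^1$ and $\mathfrak n$ lie in nilradicals of Borel subalgebras. A general conjugate of the first Borel is opposite to the second, and then $F^1\cap\mathfrak n=0$.
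\end{proof}

\section{Towers of Curves and Universal Norms}

From now on $X$ is a curve and $\fs\ne0$. Let $\bar S$ be the connected adjoint group of $\fs$, and put $\cR=\cO(\bar S)$. Let $\cI$ be the group of pairs $(\gamma_1,\gamma_2)$ of $\Qp$-automorphisms of $\fs$ having the same outer class. It acts faithfully on the variety $\bar S$ by $g\mapsto\gamma_1g\gamma_2^{-1}$.

In this section $Y$ is a smooth geometrically connected curve over $K$ with a nonconstant map to $X_K$, and $\rho$ is a de Rham representation of $G_K$ satisfying (H) and (G). We assume that $\tau$ and $\rho$ act on $\fs$ through $\bar S(\Qp)$, which can be arranged by passing to a finite cover. We obtain a homomorphism $(\tau,\rho)\colon\pi_1(Y)\to\cI$.

Let $\Gamma\subseteq\cI$ be a compact subgroup. Choose an open normal uniform subgroup $\Gamma_0$ and put $\Gamma_m=\Gamma_0^{p^m}$. Let $\Omega\subseteq\cI$ be a finite union of cosets $\delta\Gamma$, each stable under left multiplication by $\pi_1(Y)$. The finite sets $\Omega/\Gamma_m$ define \'etale covers $Y_m\to Y$. Let $J_m$ be $\Pic^0$ of the smooth compactification $Y_m^c$, and put
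\[\TT=\varprojlim T_pJ_m\subseteq H^1(\bar Y,\Zp[[\Omega]](1)).\]

For $g\in\bar S(\Qp)$ and a finite-dimensional stable subspace $V\subseteq\cR$, evaluation at $\gamma g$ gives an equivariant map $\Zp[[\Omega]]\to V^*$. The resulting images of a class $z\in H^1(K,\TT)$ in the groups $H^1(K,H^1(\bar Y,V^*(1)))$ are the \emph{moments} of $z$. Call a class in $H^1(K,M)$ \emph{$C$-trivial} if it dies in $H^1(K,M\otimes C)$. For de Rham $M$, every class in $H^1_g$ is $C$-trivial.

\begin{thm}\label{local}
If all the moments of $z\in H^1(K,\TT)$ are $C$-trivial, then $z=0$.
\end{thm}

\subsection{The Higgs field}
The Higgs field of $\tau$ is a section $\theta$ of $\gr^{-1}D_{dR}(\fs)\otimes\Omega^1_Y$. Let $\xi$ be a Berkovich point of $Y_C$ of type 2 or 3. Write $\cK_C$ for its completed residue field, $\bC$ for the completed algebraic closure of $\cK_C$, and $\Delta$ for the Galois group.

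Choose an invertible coordinate $t$ near $\xi$. In type 2 we ask that its reduction be a separating element of the residue field. In type 3 we ask that $|t|$ generate the value group modulo $|C^\times|$. Let $\kappa\colon\Delta\to\Zp(1)$ be its Kummer character.

The relative comparison theorem \cite{Sch,LZ} gives, for de Rham local systems $V$, a tensor isomorphism
\begin{equation}\label{HT}
V\otimes\bC\cong\gr D_{dR}(V)\otimes\bC
\end{equation}
under which $\sigma\in\Delta$ acts as $\exp(\kappa(\sigma)\theta)\otimes\sigma$. Here we have trivialized $\Omega^1_Y$ by $d\log t$ and chosen a suitable generator of $\Zp(1)$. In particular $\fs\otimes\bC$ acquires a grading $\fs_\xi^i$, with $\theta\in\fs_\xi^{-1}$.

\begin{lem}\label{higgs}
\begin{enumerate}
\item The element $\theta$ is nonzero. It generates the ideal $\fs'$ formed by the simple factors with nontrivial grading. The Lie algebra $\fs_\xi^{\ge1}$ is generated by $\fs_\xi^1$.
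\item Every vector of $V\otimes\bC$ fixed by an open subgroup of $\Delta$ is killed by $\theta$. Also $H^1(\Delta,\bC(1))$ is a $\cK_C$-line with basis $\kappa$.
\item The inertia group at $\xi$ has infinite image under $\tau$.
\item There is a closed disc in $Y$, defined over a finite extension of $K$, at whose Gauss point the line $\bC\theta$ contains no nonzero vector of $\fs$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\theta$ vanished identically, the Hodge filtration would be flat. The complex monodromy would then preserve both a lattice and a definite form, so $S$ would be finite.

By Proposition \ref{period}, each geometric simple factor of $D_{dR}(\fs)$ is an irreducible connection. If the corresponding component of $\theta$ vanishes, then $F^1$ is horizontal in that factor, hence zero. A nonzero component cannot vanish at the nonclassical point $\xi$.

In a frame adapted to the filtration, the connection form takes values in $F^{-1}$. So the subalgebra generated by $F^{-1}$ is horizontal, hence is everything. Thus $\fs_\xi^{-1}$ generates $\fs_\xi^{\le-1}$. Now apply an automorphism reversing the grading.

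(2) The fixed field of $\ker\kappa$ in $\bC$ is the perfectoid field $\widehat\bigoplus_i\cK_Ct^i$, where $i$ runs over $\Z[1/p]\cap[0,1)$. On the $i$th summand of \eqref{HT}, a generator of $\Zp(1)$ acts as $\exp\theta$ times a root of unity, and this root is nontrivial for $i\ne0$. So the $\Delta$-invariants lie in the summand $i=0$ and are killed by $\theta$. Galois descent extends this to open subgroups. The same decomposition and almost purity compute $H^1$.

(3) Otherwise $\fs$ would be unramified on an open subgroup of $\Delta$. By Hilbert 90 and successive approximation, the invariants of that subgroup would span $\fs\otimes\bC$. This contradicts (1) and (2).

(4) Remove from $Y_C$ small open discs around the cusps and the zeros of $\theta$, leaving an affinoid $U$. The group $\tau(\pi_1\bar Y)$ has open Frattini subgroup. If the discs are small enough, the Frattini cover stays connected over $U$, and hence so do all the covers defined by $\tau$. Their inverse limit $U_\infty$ is a compact connected space.

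Since $[\theta,\theta]=0$, the comparison theorem makes $\theta$ a section of $\fs\otimes\widehat\cO\otimes\Omega^1(-1)$ on the pro-\'etale site. It thus defines a continuous equivariant map from $U_\infty$ to the Berkovich projective space of $\fs$. If this map landed in the profinite set of $\Qp$-points, it would be constant, and monodromy would fix a line in $\fs$. That is impossible. The points where the line is irrational therefore form the preimage of a nonempty open subset of $U$, and such a subset contains a disc.
\end{proof}

\subsection{A density theorem}
Extend $K$, and let $\xi$ be a Gauss point as in Lemma \ref{higgs}(4). Let $\cK$ be its completed residue field over $K$, and take $t$ to be the coordinate of the disc. Then $\cK_C=\cK\widehat\otimes_KC$ and $G_\cK/\Delta=G_K$.

We regard $\cR$ as a union of de Rham local systems through $(\tau,\rho)$, and set
\[\cA=(\gr^0D_{dR}(\cR)\otimes\cK)^{\theta=0}\subseteq(\cR\otimes\bC)^{G_\cK}.\]
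This is a $\cK$-algebra. By \eqref{HT}, its $\bC$-span contains every matrix coefficient
\begin{equation}\label{coeff}
g\longmapsto\langle f,ge\rangle
\end{equation}
of a representation of $\bar S_{\bC}$ in which $e$ has some degree $i$ for $\rho$, while $f$ has degree $-i$ for $\xi$ and satisfies $\theta f=0$.

\begin{lem}\label{stabilizer}
Only the identity of $\cI$ fixes $\cA$ pointwise.
\end{lem}

\begin{proof}
Let $(\gamma_1,\gamma_2)$ fix $\cA$, and suppose first that $\gamma_2=1$. Take any homogeneous $f$ with $\theta f=0$ in the dual of an irreducible representation. By (H) there is a nonzero $e$ of the opposite degree, so \eqref{coeff} shows that $\gamma_1f=f$. Thus $\gamma_1$ fixes all the invariants of the unipotent group $\exp(\bC\theta)$. The quotient of $\bar S$ by this group is quasi-affine, so $\gamma_1\in\exp(\bC\theta)$. Since $\log\gamma_1$ is rational and the line $\bC\theta$ is not, $\gamma_1=1$.

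In general, the pointwise stabilizer of $\cA$ is normalized by the image of $G_\cK$. The group $\Delta$ acts through the first coordinate only. Applying the first case to commutators, we find that $\gamma_1$ commutes with $\tau(\Delta)$. Lemma \ref{higgs}(2), applied to $\End(\fs)$, gives $\gamma_1\theta=\theta$. So $\gamma_1$ preserves $\fs'$, and so does $\gamma_2$, which has the same outer class.

Now use \eqref{coeff} for the adjoint representation, with $f$ the Killing dual of $\theta$ and $e\in\fs^1_\rho$. It shows that $\gamma_2e-e$ is orthogonal to $\fs'$, hence zero. By Lemma \ref{higgs}(1) and (H), $\gamma_2$ fixes $\fu=\fs_\rho^{\ge1}$ pointwise. All functions on the factor of $\bar S$ complementary to $\fs'$ lie in the span of $\cA$, so $\gamma_2$ is also trivial on the complementary ideal.

Inside $\fs'$, it follows that $\gamma_2$ acts trivially on $\fs'/\fu^\perp=\fu^*$. It also acts trivially on the Levi algebra $\fu^\perp/\fu$, because that algebra acts faithfully on $\fu/[\fu,\fu]$. So $\gamma_2$ is unipotent, and by the same faithfulness $\log\gamma_2\in\fu$. Condition (G) gives $\gamma_2=1$, and the first case applies.
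\end{proof}

For $a\in\cA$ and a point $g$ of $\bar S$, let $a_g$ be the function $\gamma\mapsto a(\gamma g)$ on $\Omega$. Let $\mathcal B$ be the closed $\cK$-span of the functions $a_g$ with $g\in\bar S(\Qp)$. It lies in the Banach space of continuous $G_\cK$-equivariant functions $\Omega\to\bC$.

\begin{prop}\label{density}
The space $\mathcal B$ contains every equivariant function $\Omega/\Gamma_m\to\bar\cK$.
\end{prop}

\begin{proof}
By Lemma \ref{stabilizer} and Noetherianity, finitely many elements $a_1,\dots,a_r\in\cA$ already have trivial common stabilizer. The field $\bC$ has infinite transcendence degree over $\Qp$. So we may choose $g\in\bar S(\bC)$ generic over the field generated by $\Qp$ and the coefficients of the $a_i$. The functions $(a_i)_g$ then separate the points of $\Omega$.

Let $e$ be the characteristic function of a coset of $\Gamma_m$. By Kaplansky's Stone--Weierstrass theorem \cite{Kap}, some polynomial in the $(a_i)_g$ lies at distance less than $1$ from $e$. Perturb its coefficients and the point $g$ so that they are defined over a finite extension $\cK'$ of $\cK$. We obtain $h\in\cA\otimes\cK'$ and $g\in\bar S(\cK')$ with $\|h_g-e\|<1$. Hence $(h^{p^n})_g\to e$.

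The $\Qp$-points of $\bar S$ are Zariski dense. So on any finite-dimensional subspace of $\cR$, evaluation at $g$ is a $\cK'$-linear combination of evaluations at $\Qp$-points. Each $(h^{p^n})_g$ therefore lies in the closed subspace $\mathcal B\otimes_\cK\cK'$, and so does $e$. Galois descent finishes the proof.
\end{proof}

\subsection{Vanishing of universal norms}

\begin{prop}\label{norms}
If $z=(z_m)\in H^1(K,\TT)$ and each $z_m$ maps into $H^1_f(K,V_pJ_m)$, then $z=0$.
\end{prop}

\begin{proof}
Call a line bundle of $p$-power order on $\bar Y_m^c$ \emph{formal} if it extends to a semistable model with trivial reduction. These are the torsion points of the formal group of $J_m$. We claim that every line bundle $M$ of order $p^n$ becomes formal higher in the tower.

Work on one geometric component. Write $M=\cO(D)$ with $p^nD=\operatorname{div}f$, and choose a skeleton. By Lemma \ref{higgs}(3), each point of the skeleton has inertia of order divisible by $p^n$ in some finite layer. The inertia group fixes every branch at a point above it, so it fixes the nearby points lying over the skeleton. By compactness there is one layer in which all local degrees over the skeleton are divisible by $p^n$.

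Off the skeleton, a slope of $\log|f|$ is, up to sign, the degree of $\operatorname{div}f$ on a disc, and is already divisible by $p^n$. So in the chosen layer all slopes of $\log|f|$ are divisible by $p^n$. On a semistable model of that layer whose smooth locus contains the zeros and poles of $f$, the Cartier divisor of $f$ is then divisible by $p^n$. Thus $M$ extends to a line bundle killed by $p^n$.

Now go further up, until the inertia at each vertex of this model has order divisible by $p^n$. By the stability theorem for type 2 points, the residue extensions have inseparable degree divisible by $p^n$. Take a dominating semistable model. Each of its components is either contracted or maps through the $n$th power of Frobenius, and pullback by that power kills line bundles of order $p^n$. The reduction of $M$ is therefore trivial on every normalized component. It is then a point of $p$-power order of a torus over $\bar{\mathbb F}_p$, hence trivial. This proves the claim.

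Along each connected component of the tower, the constant fields form a $p$-adic Lie extension of $K$ over which $\rho$ acts trivially on $\fs$. Since $\rho$ has nonzero Hodge--Tate weights on $\fs$, this extension has infinite inertia. It is thus deeply ramified, by Sen's theorem. Over a deeply ramified field, a cocycle with values in the formal torsion points of an abelian variety is a Kummer class \cite[Proposition 4.3]{CG}.

Consequently every $y\in H^1(K,J_m[p^\infty])$ pulls back to a Kummer class $y'$ in some layer $m'$. By Tate duality, $\langle z_m,y\rangle=\langle z_{m'},y'\rangle=0$. So $z_m=0$ for all $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{norms} it suffices to show that each $z_m$ lies in $H^1_f$. For this we may extend $K$ and choose $\xi$ as above.

Integration against a continuous equivariant function $a\colon\Omega\to\bC$ gives a continuous $G_K$-equivariant map
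\[\TT\to H^1(\Delta,\Zp[[\Omega]](1))\to H^1(\Delta,\bC(1))=\cK_C.\]
Let $\ell(a)$ be the image of $z$ in $H^1(K,\cK_C)$, which is a $\cK$-line by Tate's theorem. Both of these cohomology lines are finite-dimensional over the relevant complete field. By the open mapping theorem, the projections from cocycles to classes are therefore bounded. Hence $\ell$ is a continuous $\cK$-linear form.

For the functions $a_g$, the displayed map factors through some $H^1(\bar Y,V^*(1))\otimes C$. So $\ell(a_g)=0$ by hypothesis. By Proposition \ref{density}, $\ell$ vanishes on all equivariant functions $\Omega/\Gamma_m\to\bar\cK$. These form the algebra of the fiber of $Y_m$ over $\xi$.

For such a function $a$, the displayed map is the Hodge--Tate map $V_pJ_m\to H^0(Y_m^c,\Omega^1)\otimes C$ followed by $\omega\mapsto\operatorname{Tr}(a\omega)/d\log t$. Indeed, the Hodge--Tate map is defined by the identification $R^1\nu_*\widehat\cO(1)=\Omega^1$, under which $\kappa$ corresponds to $d\log t$ \cite[\S3]{Sch2}.

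The image of $z_m$ under the Hodge--Tate map is $\omega_m\log\chi$, where $\chi$ is the cyclotomic character and $\omega_m\in H^0(Y_m^c,\Omega^1)$. We conclude that $\omega_m$ vanishes at every point above $\xi$, so $\omega_m=0$. The kernel of the Hodge--Tate map on $V_pJ_m\otimes C$ is a sum of copies of $C(1)$, and $H^1(K,C(1))=0$. Thus $z_m$ is $C$-trivial.

No positive Tate twist of $V_pJ_m$ has weight zero, so $z_m$ also dies in $H^1(K,V_pJ_m\otimes B_{dR}^+)$. It therefore lies in $H^1_g$, which equals $H^1_f$ for an abelian variety \cite[Example 3.11]{BK}.
\end{proof}

\section{Applications to Fundamental Groups}

\subsection{Ranks of Iwasawa modules}
Put $\Lambda=\Zp[[\Gamma]]$, and measure ranks over $\Zp[[\Gamma_0]]$. Call a sequence of vector spaces \emph{negligible} if its dimensions are $o([\Gamma:\Gamma_m])$. Harris' theorem \cite{Har} says that for a finitely generated module $M$,
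\[\dim(M_{\Gamma_m}\otimes\Q)=(\operatorname{rk}M+o(1))\,[\Gamma_0:\Gamma_m].\]
Rank is additive, so the functor $M\mapsto(M_{\Gamma_m}\otimes\Q)_m$ is exact modulo negligible sequences.

\begin{lem}\label{ranks}
Let $G$ be $G_T$ or the Galois group of a local field, and let $\TT$ come from a tower of curves as above. Then $H^1(G,\TT)$ is finitely generated, and
\[H^1(G,\TT)_{\Gamma_m}\otimes\Q\to H^1(G,V_pJ_m)\]
has negligible kernel and cokernel. If $\Gamma$ is a quotient of $G_T$, the same holds for the coefficients $\Lambda$ and $\Lambda(1)$.
\end{lem}

\begin{proof}
The geometric cohomology of the tower is computed by a finite complex of finite free $\Lambda$-modules, whose coinvariants compute the cohomology of the layers. The modules $\TT$ and $T_pJ_m$ are the kernels of the residue maps at the cusps. By exactness, $\TT_{\Gamma_m}\otimes\Q\to V_pJ_m$ has negligible kernel and cokernel.

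Now take a minimal projective resolution of $\Zp$ over $\Zp[[G]]$. Each indecomposable projective occurs finitely often in each degree, since $G$ has finite cohomology with finite coefficients. Only finitely many simple modules occur in our coefficients, since $\Gamma_0$ is pro-$p$. So cohomology is computed by a complex whose terms are finite sums of images of fixed idempotents of $\Zp[[G]]$. Apply exactness again.
\end{proof}

\subsection{Global classes that are not de Rham}
The $S$-isotypic components of $\mathcal U^{ab}$ are finite-dimensional, and $G_T$ permutes them with finite orbits. So there is a tower of abelian levels $N_0=S,N_1,N_2,\dots$ whose kernels $Q_n$ are direct factors of $\mathcal U^{ab}=\varprojlim Q_n$.

Fix a de Rham cocycle $c\colon G_T\to S(\Qp)$ and put $\rho=\rho_c$. The group $\Pi=\pi_1(\mathcal X[1/p])$ acts on the variety $S$ by $g\mapsto\tau(\gamma)g\rho(\gamma)^{-1}$. We have
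\[H^1(\bar X,\cO(S))=\Hom_S(\mathcal U^{ab},\cO(S))=\varinjlim{}_cQ_n^*,\]
where the second map is evaluation at $1$ and the subscript denotes twisting by $c$. To see the Galois action, use $S$-equivariance to replace $\alpha$ by $\rho$; the resulting action on $S$ fixes $1$. Let $\mathcal H$ be the space of classes in $\varinjlim H^1(G_T,{}_cQ_n^*(1))$ that vanish at the places of $T$ not above $p$.

A \emph{test curve} consists of the following data:
\begin{itemize}
\item a smooth geometrically connected curve $Y/K$;
\item nonconstant maps $p_\sigma\colon Y\to X\otimes_\sigma K$, indexed by a nonempty set of embeddings $\sigma\colon F\to K$, whose joint geometric monodromy group $S'\subseteq\prod_\sigma S$ is connected;
\item an $S'$-orbit $P\subseteq\prod_\sigma S$ of a $\Qp$-point which is stable under $\pi_1(Y)$.
\end{itemize}
Pulling back and restricting functions to $P$ gives a map
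\[\beta=\sum_\sigma p_\sigma^*\colon\ \mathcal H\to H^1\big(K,H^1(\bar Y,\cO(P))(1)\otimes C\big).\]

\begin{prop}\label{global}
If $\rho$ satisfies \textup{(H)} and \textup{(G)} at one of the embeddings $\sigma_0$, then $\beta$ has infinite-dimensional image.
\end{prop}

\begin{proof}
The action of $\Pi$ on the components of $S$ defines a geometrically connected cover of $X$, and $P$ determines a lift of each $p_\sigma$ to it. By Shapiro's lemma we may pass to this cover and assume that $S$ is connected. We may also extend $K$. Now $\cR\subseteq\cO(S)$.

Let $\Gamma$ be the image of $\Pi$ in $\cI$. It defines a tower $X_m\to X$ over $F$. Write $J^X_m$ and $\TT^X$ for its Jacobians and their limit Tate module. These are unramified outside $T$, because the tower is tame along the boundary.

\emph{Step 1: comparing the embeddings.} Each projection $S'\to\bar S$ is surjective. Let $\mathcal S$ be the set of $\sigma$ for which it has the same kernel as the projection at $\sigma_0$. For $\sigma\in\mathcal S$, the projection $P\to\bar S$ at $\sigma_0$ is the projection at $\sigma$ followed by some $\delta_\sigma\in\cI$. Let $\pi_1(Y)$ act on $\cI$ through $\sigma_0$. Then $\delta_\sigma\Gamma$ is stable, and the tower it defines is the pullback of $(X_m)$ by $p_\sigma$.

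Put $\Omega=\bigcup_{\sigma\in\mathcal S}\delta_\sigma\Gamma$, and define $J_m$ and $\TT$ as in Section 4. The sum of the pullbacks over $\mathcal S$ gives compatible homomorphisms of abelian varieties
\[\psi_m\colon(\Res_{F/\Q}J_m^X)_{\Qp}\to\Res_{K/\Qp}J_m,\]
and hence a $\Lambda$-linear map $\psi\colon H^1(G_T,\TT^X)\to H^1(K,\TT)$.

\emph{Step 2: the image of $\psi$ has positive rank.} The local groups $H^1(F_v,V_pJ_m^X)$ vanish for $v\nmid p$. By Poitou--Tate duality, the image of $H^1(G_T,V_pJ_m^X)$ in the sum of the local groups above $p$ is Lagrangian.

Up to isogeny, the source of $\psi_m$ is a product $B_1\times B_2$, orthogonal for the polarization, with $B_1=(\ker\psi_m)^\circ$. The space $H^1(\Qp,V_pB_i)$ is symplectic of dimension $2\dim B_i$. A Lagrangian meets the first of these spaces in dimension at most $\dim B_1$. Its image under $\psi_m$ thus has dimension at least $\dim B_2$. Moreover $\dim B_2\ge\dim J_m^X$, since $p_{\sigma_0}^*$ has finite kernel.

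The geometric monodromy is not virtually abelian, so the components of some $X_m$ have genus at least two. By Riemann--Hurwitz, $\dim J_m^X\ge\epsilon[\Gamma:\Gamma_m]$ for large $m$ and some $\epsilon>0$. Lemma \ref{ranks} now gives the claim.

\emph{Step 3: passing to moments.} The ring $\cR$ is the sum of its isotypic components over $\Qp$. Invariant integration identifies $\cR^*$ with their product, $\cI$-equivariantly. Call a component \emph{faithful} if $\bar S$ acts faithfully on it. Let $\mathfrak a\subseteq\Lambda$ be the annihilator of all the other components.

The geometric monodromy is open in $\bar S(\Qp)$. So $\mathfrak a$ contains a nonzero product $\prod(\gamma_i-1)$, with one $\gamma_i\in\Gamma_0$ in each $\Qp$-simple factor of $\bar S$. Let $\mathbb H\subseteq H^1(G_T,\TT^X)$ be obtained by taking the classes that vanish at the places of $T$ not above $p$ and multiplying by $\mathfrak a$. By Lemma \ref{ranks} it has full rank, so $\psi(\mathbb H)$ has positive rank.

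The moments of a class $z\in\mathbb H$ lie in $\mathcal H$. On unfaithful components they vanish, and so do those of $\psi(z)$. Consider a faithful component, viewed inside $\cO(P)$ through $\sigma_0$. Only the embeddings in $\mathcal S$ contribute to this component of $\beta$. So the corresponding moment of $\psi(z)$, tensored with $C$, is a component of the image under $\beta$ of a finite sum of moments of $z$.

Suppose that $\beta$ had finite-dimensional image. This image would involve only finitely many isotypic components. On all other components, the moments of every class in $\psi(\mathbb H)$ would be $C$-trivial. The remaining moments impose finitely many $\Qp$-linear conditions. By Theorem \ref{local}, $\psi(\mathbb H)$ would then embed in a finite-dimensional $\Qp$-vector space. This is impossible for a module of positive rank.
\end{proof}

\subsection{Proof of Theorem \ref{C}}\label{finite}
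Put $\mathbf X=(\Res_{F/\Q}X)_{\Qp}$ and fix $x\in\mathbf X(\Qp)$. Apply Proposition \ref{period} at each $v\mid p$, and take the product of the Weil restrictions. We obtain a closed polydisc $B\ni x$ and period maps $\Phi_n\colon B\to\cF_n$ at the levels $N_n$. These $\cF_n$ are the period domains of $x$.

Let $\cZ_n$ be the scheme of pairs $(c,\iota)$ of the following kind. The cocycle $c$ is a point of $Z^1_{g,\bt}(G_T,N_n)$, and $\iota$ is a collection of unfiltered isomorphisms $D_{pst}(\rho_c|G_{F_v})\cong D_{pst}(\rho_{x_v})$ carrying the filtration into $\cF_n$. By Theorem \ref{algebraic} and Section \ref{diagram}, $\cZ_n$ is of finite type, and the filtration defines a morphism $\per\colon\cZ_n\to\cF_n$.

The map $\Phi_n$ sends the locus at level $N_n$ into $\per(\cZ_n(\Qp))$. Part (1) of Theorem \ref{C} is the statement that this last set is not Zariski dense for large $n$.

For $y\in\cZ_0$, let $I_n(y)\subseteq\cF_n$ be the image of the fiber of $\cZ_n$ over $y$. Suppose that $y=(c,\iota)$ is a $\Qp$-point, and put $\mathbf Q_n=\bigoplus_{v\mid p}\Ind_{F_v}^{\Qp}{}_cQ_n$. The fiber of $\cF_n$ over $\per(y)$ is a torsor under $D_{dR}(\mathbf Q_n)/F^0$.

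\begin{lem}\label{reciprocity}
Let $\eta\in\mathcal H$ be defined at level $n$. The linear form $u\mapsto\langle\eta,\exp u\rangle$ vanishes on differences of points of $I_n(y)$. If it vanishes on $D_{dR}(Q')/F^0$ for a subrepresentation $Q'\subseteq\mathbf Q_n$, then the image of $\eta$ in $H^1(\Qp,Q'^*(1))$ is $C$-trivial.
\end{lem}

\begin{proof}
We may extend coefficients. Two lifts of $y$ differ by a global ${}_cQ_n$-torsor. Their unfiltered isomorphisms give an invariant point of this torsor over $B_{crys}^{\varphi=1}$, and a filtered isomorphism gives an invariant point over $B_{dR}^+$. Modulo $F^0$, the difference of these points is the difference $u$ of the two filtrations. By the definition of the Bloch--Kato exponential, the local class of the torsor is $\pm\exp u$. Global reciprocity gives the first assertion. The second holds because the annihilator of $H^1_e$ is $H^1_g$ \cite[Proposition 3.8]{BK}.
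\end{proof}

\begin{lem}\label{baire}
Let $\mathcal T$ be a scheme of finite type over $\Qp$ or over an affinoid algebra. A decreasing sequence of constructible subsets, each of which has a $\Qp$-point, has a common $\Qp$-point.
\end{lem}

\begin{proof}
The Zariski closures of their sets of $\Qp$-points stabilize. Take an irreducible component of the limit. Its $\Qp$-points are dense, so its regular $\Qp$-points form a nonempty $p$-adic manifold. Each set in the sequence contains a dense Zariski open subset of the component, hence a dense open subset of this manifold. Apply Baire's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(1)]
Fix $v\mid p$. Let $\mathcal T\subseteq\cZ_0$ be the preimage of the dense open set given by Lemma \ref{generic} at $v$. For $y\in\mathcal T(\Qp)$, apply Proposition \ref{global} with a single embedding, with $Y$ a finite cover of $X$, and with $P$ a component of $S$. By Lemma \ref{reciprocity}, the codimension of $I_n(y)$ in its fiber tends to infinity.

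This codimension is constructible in $y$ and nondecreasing in $n$. By Lemma \ref{baire}, for some $n$ it exceeds $\dim\cZ_0$ at all points of $\mathcal T(\Qp)$. The union of these sets $I_n(y)$ then lies in a proper closed subset of $\cF_n$. The remaining points of $\per(\cZ_n(\Qp))$ lie over a proper closed subset of $\cF_0$.
\end{proof}

When $F=\Q$ the polydisc $B$ is a disc. A nonzero equation for the Selmer image pulls back to a nonzero analytic function on $B$, and finiteness follows. In general we must also exclude analytic subvarieties of $B$.

For this we use the Ax--Schanuel theorem of \cite[Theorem A]{BCFN}, in the following form. Let a flat principal bundle on a smooth variety $V$ have differential Galois group equal to its structure group $M$. Suppose that no proper Lie subalgebra of $\operatorname{Lie}M$ is Zariski dense. Then an irreducible horizontal germ with Zariski dense projection to $V$ has Zariski closure of dimension at least $\dim M$.

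The hypothesis on $M$ holds for an extension of a semisimple group by a unipotent one, since a Zariski dense subalgebra contains the derived algebra. The theorem applies to $p$-adic germs as well. To see this, embed $\Qp$ in $\mathbb C$, intersect the Zariski closure of the germ with the complex leaf, and take a component whose completion contains the germ.

\begin{proof}[Proof of Theorem \ref{C}(2)]
By compactness it suffices to treat $B$. The analytic Zariski closures in $B$ of the loci at the levels $N_n$ decrease, so they stabilize. Suppose that the limit has an irreducible component $E$ of positive dimension. The locus at every level is Zariski dense in $E$.

Let $V$ be the smooth locus of the algebraic Zariski closure of $E$ in $\mathbf X$. It is geometrically irreducible, since its rational points are dense. For each $v$, only finitely many points of the disc at $v$ violate (G), by Proposition \ref{period} and Lemma \ref{generic}. Whenever the $v$-coordinate is nonconstant on $V$, remove the preimages of these points from $V$.

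The tautological maps from $V$ to the conjugates of $X$ give a smooth proper family over $V$. The geometric monodromy group $N_n'\subseteq\prod_\sigma N_n$ of $V$ is a level for this family. Let $Q_n'$ be its unipotent radical. By Proposition \ref{period}, the differential Galois group over $V$ is the de Rham form of $N_n'$.

By analytic continuation along $E$, the image $\Phi_n(E)$ lies in a single closed orbit $O_n\subseteq\cF_n$ of this group. The fiber of $O_n\to O_0$ over $\Phi_0(x')$ is a torsor under $D_{dR}(Q_n')/F^0$, computed at $x'$. By Ax--Schanuel, the horizontal lift of $E$ has Zariski closure of codimension at most $\dim V$ in the principal bundle. The filtration maps that bundle equivariantly onto $O_n$, so
\begin{equation}\label{AS}
\operatorname{codim}\big(\overline{\Phi_n(E)},O_n\big)\le\dim V\qquad\text{for all }n.
\end{equation}

Let $\mathcal T=(E\cap V)\times_{\cF_0}\cZ_0$, viewed as a scheme over $\cO(E)$. Take $(x',y)\in\mathcal T(\Qp)$, with $y=(c,\iota)$. Then $\iota$ gives filtered isomorphisms between the modules of $\rho_c$ and of $\rho_{x'}$. It therefore comes from a $\Qp$-point of $\prod_\sigma S$ fixed by the Galois group of $x'$.

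Choose a smooth curve in $V$ through $x'$. Pass to a finite cover $Y$ with connected monodromy and a rational point above $x'$. Keep the embeddings whose coordinates are nonconstant on $Y$, and let $P$ be the orbit of the fixed point. This is a test curve, and (H) and (G) hold by our choice of $V$.

The map $\mathbf Q_n^*\to H^1(\bar Y,\cO(P))$ is dual to a map from the unipotent radical of the relative completion of $Y$. It therefore factors through $Q_n'^*$. By Proposition \ref{global} and Lemma \ref{reciprocity}, the codimension of $I_n(y)\cap O_n$ in the fiber of $O_n$ tends to infinity.

This codimension is again constructible in $y$ and nondecreasing in $n$. By Lemma \ref{baire}, for some $n$ it exceeds $\dim\cZ_0+\dim V$ on all of $\mathcal T(\Qp)$. So $\Phi_n$ maps the locus in $E\cap V$ into a closed subset of $O_n$ of codimension greater than $\dim V$. Since the locus is dense in $E$, this contradicts \eqref{AS}.
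\end{proof}

\subsection{An example: modular curves and the projective line minus three points}
Let $X=Y_1(M)$ over $\Q$, with $M\ge4$, and take its universal elliptic curve. The case $M=4$ is $\mathbb P^1\setminus\{0,1,\infty\}$. Eisenstein classes give abelian levels with kernels
\[\bigoplus_{j=1}^{n}\Sym^{2j}(\mathcal L_b^*)(1);\]
see \cite[Chapter 7]{Kan}. Finiteness at these levels is proved in \cite{Kan} under the Fontaine--Mazur conjecture and further assumptions, and in \cite{CZ} under the Bloch--Kato conjecture. The proof of Theorem \ref{C} uses cuspidal classes, but a simpler version of it treats these levels too.

\begin{thm}
For $p\notin\Sigma$ and all large $n$, the locus of the $n$th Eisenstein level meets $\mathcal X(\Zp)$ in a finite set.
\end{thm}

\begin{proof}
Fix $x\in\mathcal X(\Zp)$ and $y=(c,\iota)\in\cZ_0(\Qp)$, and let $\rho$ be the twist of $\mathcal L_b$ by $c$. At $p$ it is crystalline, with the Frobenius and the Hodge numbers of an elliptic curve. The Bloch--Kato dimension formulas then give $H^1_g(\Qp,\Sym^k\rho)=0$ for $k>0$. By the proof of Theorem \ref{C}(1), it is enough to find, for infinitely many even $k$, a class in $H^1(G_T,\Sym^k\rho)$ which vanishes at $\Sigma$ but not at $p$.

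Let $\Gamma$ be the image of $\rho$ modulo $\pm1$. The cyclotomic character factors through $\Gamma$. So $\Lambda(1)$ is isomorphic to $\Lambda$ up to an automorphism of the ring, and every prime has infinite decomposition group in $\Gamma$. By Lemma \ref{ranks}, the local $H^1$ of $\Lambda$ is torsion at $\Sigma$ and has positive rank at $p$.

By Poitou--Tate duality, the global images at $p$ for $\Lambda$ and for $\Lambda(1)$ have complementary ranks. These ranks are equal, so they are positive. Hence the classes $z\in H^1(G_T,\Lambda)$ vanishing at $\Sigma$ have an image $\mathbb L$ of positive rank in $H^1(\Qp,\Lambda)$.

Each vector $e\in\Sym^k\rho$, with $k$ even, gives a specialization $z_e\in H^1(G_T,\Sym^k\rho)$. Suppose that these vanish at $p$ for all but finitely many $k$. Then they vanish for all even $k\ge0$ on a submodule $\mathbb L'\subseteq\mathbb L$ of the same rank.

For $z\in\mathbb L'$ and $z'\in H^1(\Qp,\Lambda(1))$, local duality defines a measure on $\Gamma$. Its integral against a matrix coefficient of $\Sym^k\rho$ is a cup product with some $z_e$, and so is zero. These matrix coefficients span a dense space of continuous functions. Indeed, if $w\in C^2$ has $\Qp$-independent coordinates, the even polynomials in $\gamma w$ separate the points of $\Gamma$, and Kaplansky's theorem applies.

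Thus $\mathbb L'$ is orthogonal to all of $H^1(\Qp,\Lambda(1))$. By local duality and Lemma \ref{ranks} it has rank zero, a contradiction.
\end{proof}

\end{document}
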